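\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Sphere packings in dimension 4]{Sphere packings in dimension 4: a new density bound and a sharp theorem for $D_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every packing of congruent balls in $\R^4$ has density less than $0.634$. This improves the bound $0.636108$ that Cohn, de Laat and Salmon obtained by semidefinite programming. We also prove the conjectured sharp bound $\pi^2/16$, attained by the lattice $D_4$, for all packings in which no five balls are nearly mutually tangent. In that class we obtain a stability estimate that is linear in the density deficit.

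The proofs need no computer. They express circumradii as sums over walks, and they use the fact that regular simplices do not fit around a triangle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{sphere packing problem} asks for the largest proportion $\delta(B^n)$ of $\R^n$ that congruent non-overlapping balls can cover. Beyond the line and the plane, the answer is known for $n=3$ by Hales \cite{Hal05}, for $n=8$ by Viazovska \cite{Via17}, and for $n=24$ by Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}. In the last two dimensions B\"or\"oczky, Radchenko and Ramos \cite{BRR} proved stability: a nearly optimal packing resembles the optimal lattice in most windows of a suitable size.

The lowest dimension missing from this list is $n=4$. Korkine and Zolotareff \cite{KZ} proved in 1872 that the densest lattice packing there comes from
$$
D_4=\{x\in\Z^4:\ x_1+x_2+x_3+x_4\in 2\Z\}.
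$$
Its density is $\pi^2/16=0.616850\ldots$, and it is conjectured that no packing is denser. The following upper bounds for $\delta(B^4)$ have been established; see \cite[Table~1.1]{CLS} for the last three.
\begin{enumerate}
\item[(i)] The simplex bound of Rogers \cite{Rog} is $\sigma_4=0.64781\ldots$.
\item[(ii)] The linear programming bound of Cohn and Elkies \cite{CE} gives $0.647705$.
\item[(iii)] De Laat, Oliveira and Vallentin \cite{LOV} strengthened it to $0.644422$.
\item[(iv)] The three-point bound of Cohn, de Laat and Salmon \cite{CLS} gives $0.636108$.
\end{enumerate}
Li \cite{Li} showed that the linear programming bound is not sharp for $n=4$. Hence the auxiliary functions on which \cite{Via17,CKMRV,BRR} rely have no counterpart for $D_4$. A different route is the $24$-cell conjecture on the volume of a single Voronoi cell, surveyed by Musin \cite{Mus}. It is the subject of the recent preprint \cite{BBMB}, which we do not use.

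Our first result is a new upper bound.

\begin{theorem}\label{thm:bound}
Every packing of congruent balls in $\R^4$ has upper density less than $0.634$.
\end{theorem}

Our second result locates the only possible obstruction to the optimality of $D_4$. We use balls of radius $\frac{\sqrt2}{2}$, so that the set $\Xi$ of centers has pairwise distances at least $\sqrt2$. The centers of five mutually tangent balls form a regular simplex of circumradius $\sqrt{4/5}$. We call the convex hull of five centers a \emph{tight simplex} if they lie in an open ball of radius $\sqrt{6/7}$. This radius is only $3.6\%$ larger than the least possible one.

\begin{theorem}\label{thm:sharp}
Let $\Xi+\frac{\sqrt2}{2}B^4$ be a periodic packing whose tight simplices cover a proportion $\nu$ of space. Then its density is at most
$$
\frac{\pi^2}{16}+\Big(\sigma_4-\frac{\pi^2}{16}\Big)\nu .
$$
Moreover, every packing without tight simplices, periodic or not, has upper density at most $\pi^2/16$. The $D_4$ packing has no tight simplices and attains this bound.
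\end{theorem}

\begin{remark}
Five centers do not form a tight simplex if the root mean square of their ten distances is at least $1.036$ ball diameters. The hypothesis thus forbids one small family of five-point configurations, and no resemblance to a lattice is assumed.
\end{remark}

In this class we also have an analogue of the stability theorems of \cite{BRR}. Probabilities refer to a uniform point in a fundamental domain of the period lattice.

\begin{theorem}\label{thm:stab}
There is an absolute constant $C$ with the following property. Let $\Xi+\frac{\sqrt2}{2}B^4$ be a periodic packing without tight simplices, of density at least $(1-\varepsilon)\pi^2/16$. Let $R\ge1$ and $0<p<1$, and assume that $\varrho=CR^6\varepsilon/p\le\frac14$.

Then, with probability at least $1-p$, a point $x$ admits a congruent copy $\Lambda$ of $D_4$ such that
$$
\Xi\cap(x+RB^4)\subset\Lambda+\varrho B^4
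\qquad\text{and}\qquad
\Lambda\cap(x+RB^4)\subset\Xi+\varrho B^4 .
$$
\end{theorem}

We do not prove that $\delta(B^4)=\pi^2/16$. Packings with a positive proportion of tight simplices remain to be excluded.

The proofs have three ingredients. First, we truncate the Voronoi cells at $\sqrt2$ times the radius of the balls and cut them into orthoschemes. This is the decomposition of Rogers \cite{Rog}, with the truncation used in dimension $3$ by Marchal \cite{Mar} and Hales \cite{Hal12}. In dimension $4$, only the pieces inside simplices of small circumradius can be denser than $D_4$.

Second, we show that if such a simplex is not regular, then a definite proportion of its faces are not regular either (Lemma~\ref{lem:walk}). This is the main new tool. It bounds the density in a simplex, which depends on ten edge lengths, by a rational function of one variable.

Third, the dihedral angle of the regular simplex is $75.5\ldots^\circ$, so four of them leave a large gap around a triangle and five do not fit. We turn this into a planar inequality for the two-dimensional Voronoi faces. Angle defects were used in this spirit by Robinson \cite{Rob} on the sphere, and K.~Bezdek \cite{Bez} used two-dimensional Voronoi faces to improve Rogers' bound for $n\ge8$.

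Section~\ref{sec:prelim} sets up the decomposition and proves the inequality on faces. The periodic cases of Theorems~\ref{thm:sharp} and~\ref{thm:bound} are proved in Sections~\ref{sec:simplex} and~\ref{sec:planar}, and Theorem~\ref{thm:stab} in Section~\ref{sec:stab}. Section~\ref{sec:general} treats finite and general packings.

\section{Preliminaries}\label{sec:prelim}

We write $B^4$ for the closed unit ball and $V$ for volume. Until Section~\ref{sec:general}, $\Xi\subset\R^4$ is a nonempty periodic set with pairwise distances at least $\sqrt2$. We denote by $\delta(\Xi)$ the density of $\Xi+\frac{\sqrt2}{2}B^4$, and by $\theta\le1$ the proportion of space covered by $\Xi+B^4$.

\subsection{Clusters and their excess}
A \emph{cluster} is a nonempty subset $F\subset\Xi$ contained in an open ball of radius $1$. Let $o_F$ be the center of the smallest ball containing $F$, and let $s_F<1$ be its squared radius. The first lemma is a standard fact about vectors with negative inner products.

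\begin{lemma}\label{lem:cluster}
A cluster $F$ is affinely independent, and $\|v-o_F\|^2=s_F$ for all $v\in F$. We have $o_F=\sum_{v\in F}\lambda_vv$ with $\sum\lambda_v=1$ and all $\lambda_v>0$. Every $w\in\Xi\setminus F$ satisfies $\|w-o_F\|^2>s_F$.
\end{lemma}

\begin{proof}
Take $o_F$ as the origin. Distinct $v,w\in F$ satisfy $\langle v,w\rangle\le s_F-1<0$. Suppose that $0=\sum\lambda_ww$ is a convex combination. If $\lambda_v=0$, then the inner product with $v$ gives a contradiction. Thus every such combination has full support.

The center of the smallest enclosing ball is a convex combination of the points on its boundary, so all of $F$ lies on that boundary. An affine dependence would allow us to make some coefficient vanish, so there is none. Finally, if $\|w\|^2\le s_F$ for some $w\in\Xi\setminus F$, then $F\cup\{w\}$ is a cluster with the same smallest ball and $\lambda_w=0$, which is impossible.
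\end{proof}

In particular $\#F\le5$. We define the \emph{excess} of a cluster by
$$
e(F)=\frac1{1-s_F}-\#F .
$$
A five-point cluster spans a tight simplex exactly when $e(F)<2$.

For distinct $v,w\in F$ put $a_{vw}=\frac12\|v-w\|^2-1\in[0,1)$, and put $a_{vv}=0$. The \emph{weight} of a walk $(v_0,\dots,v_k)$ in $F$ is $a_{v_0v_1}\cdots a_{v_{k-1}v_k}$. A walk with no steps has weight $1$.

\begin{lemma}\label{lem:walk}
The excess $e(F)$ is the total weight of the walks in $F$ with at least one step. Consequently it is nonnegative and increasing in $F$, and
\begin{equation}\label{eq:super}
e(F'\cup F'')\ge e(F')+e(F'')-e(F'\cap F'')
\end{equation}
for intersecting subsets $F',F''$ of a cluster. If $m=\#F\ge3$, then
\begin{equation}\label{eq:walk}
\sum_{v\in F}\lambda_v\,e(F\setminus\{v\})\ \ge\ \frac{m-2}{m+e(F)}\,e(F).
\end{equation}
\end{lemma}

\begin{proof}
Take $o_F=0$ and let $A=(a_{vw})$. The entries of $I-A$ are $\langle v,w\rangle+1-s_F$. This matrix is positive definite because $F$ is affinely independent. As $A$ has nonnegative entries, its spectral radius is therefore less than $1$. Since $(I-A)\lambda=(1-s_F)\mathbf 1$, we obtain
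$$
y:=\frac{\lambda}{1-s_F}=\sum_{k\ge0}A^k\mathbf 1 .
$$
Thus $y_v=(m+e(F))\lambda_v$ is the total weight of the walks starting at $v$. Summing over $v$ proves the first assertion, and \eqref{eq:super} follows. Keeping only the walks that alternate between $v$ and $w$ gives $y_v\ge(1-a_{vw})^{-1}$, that is,
\begin{equation}\label{eq:y}
1+a_{wv}y_v\le y_v .
\end{equation}

Fix $v$ and consider the walks with at least one step whose first two vertices differ from $v$. Group them by their longest initial segment $\omega$ that avoids $v$. This segment is a walk in $F\setminus\{v\}$ with at least one step; let $w$ be its last vertex. A walk in the group either equals $\omega$, or steps from $w$ to $v$ and then continues arbitrarily. So the weight of the group is $1+a_{wv}y_v$ times the weight of $\omega$. By \eqref{eq:y}, all the groups together have weight at most $y_v\,e(F\setminus\{v\})$.

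Each walk with at least one step is counted for exactly $m-2$ choices of $v$. Hence $(m-2)e(F)\le\sum_vy_v\,e(F\setminus\{v\})$, which is \eqref{eq:walk}.
\end{proof}

\subsection{Flags}
For a cluster $F$, its truncated Voronoi face is
$$
D(F)=\{x:\ \|x-v\|={\rm dist}(x,\Xi)\le1\text{ for all }v\in F\}.
$$
It lies in the flat through $o_F$ orthogonal to ${\rm aff}\,F$, and it is the intersection of a polyhedron with the ball of radius $\sqrt{1-s_F}$ about $o_F$. By Lemma~\ref{lem:cluster}, $o_F$ is an interior point of $D(F)$ in this flat. The boundary of $D(F)$ consists of the sets $D(F\cup\{v\})$, where $F\cup\{v\}$ is a cluster, and of a spherical part $\Sigma(F)$.

We cone from $o_F$ over the boundary of $D(F)$, beginning with $\#F=1$, and repeat this on each flat part of the boundary. Up to a null set, this divides $\Xi+B^4$ into pieces indexed by \emph{flags} $F_0\subset\dots\subset F_k$ of clusters, where $\#F_j=j+1$ and $0\le k\le4$. With $o_j=o_{F_j}$, the piece of a flag consists of the points
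\begin{equation}\label{eq:piece}
x=o_0+\sum_{j=1}^kt_j(o_j-o_{j-1})+t_{k+1}(q-o_k),\qquad 1\ge t_1\ge\dots\ge t_{k+1}\ge0,\quad q\in\Sigma(F_k).
\end{equation}
The last term is omitted when $k=4$. The pieces with a given $F_4$ tile the simplex ${\rm conv}\,F_4$.

Put $s_j=s_{F_j}$ and $e_j=e(F_j)$ for $j\le k$, and put $s_j=1$ and $e_j=\infty$ for $k<j\le4$. Functions of $e_j$ are extended to $\infty$ by their limits. Then
\begin{equation}\label{eq:z}
s_j=\frac{j+z_j}{j+1},\qquad\text{where}\quad z_j=\frac{e_j}{j+1+e_j}\in[0,1].
\end{equation}
We write $\E$ for the expectation with respect to a uniform point $x$ of $\Xi+B^4$ modulo the periods. The flag of $x$ is then a random flag.

Let $\xi_2\ge\xi_3\ge\xi_4$ be three independent uniform variables in $[0,1]$, put in order, and let $\xi_1=1$, $\xi_5=0$. For any positive $s_1,\dots,s_4$, define $d(s_1,\dots,s_4)$ to be the mean of $1/(4S^2)$, where
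\begin{equation}\label{eq:S}
S=\sum_{j=1}^4(\xi_j^2-\xi_{j+1}^2)\,s_j .
\end{equation}

\begin{lemma}\label{lem:flag}
The random flag has the following properties.
\begin{enumerate}
\item[(a)] $\delta(\Xi)=\theta\,\E\,d(s_1,\dots,s_4)$.
\item[(b)] Given $k$ and $F_j,\dots,F_k$, where $j\ge1$, we have $F_{j-1}=F_j\setminus\{v\}$ with probability $\lambda_v$. Here the $\lambda_v$ are the barycentric coordinates of $o_j$ in $F_j$.
\item[(c)] Given $F_2=T$, the point
$$
x'=o_2+t_2^{-1}\big(x-o_0-t_1(o_1-o_0)-t_2(o_2-o_1)\big)
$$
is uniform in the planar set $D(T)$. Its position in $D(T)$ determines $k$ and $F_3,\dots,F_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors in \eqref{eq:piece} are mutually orthogonal, and $h_j=\|o_j-o_{j-1}\|=\sqrt{s_j-s_{j-1}}$. For $k<4$ the volume element is proportional to $t_{k+1}^{3-k}$, and for $k=4$ it is constant. So on each piece the $t_j$ are distributed as the largest, second largest, and so on, of four independent uniform variables. Therefore $\|x-o_0\|^2=t_1^2S$, where $S\ge\frac12$ is distributed as in \eqref{eq:S} and is independent of $t_1$. The distribution function of $t_1$ is $t^4$. Given $S$, the point $x$ thus lies in the ball of radius $\frac{\sqrt2}{2}$ about $o_0$ with probability $1/(4S^2)$. This proves (a).

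The volume of a piece is $h_1\cdots h_k$ times a number that depends only on $F_k$. The orthoschemes ${\rm conv}\{o_0,\dots,o_j\}$ have volume $h_1\cdots h_j/j!$ and tile ${\rm conv}\,F_j$. Those with $F_{j-1}=F_j\setminus\{v\}$ tile the cone with apex $o_j$ over that facet, which takes up the proportion $\lambda_v$ of the simplex. This proves (b).

Given $F_0,F_1,F_2$, the pieces form a cone over a cone over $D(F_2)$, and $x'$ is the result of the two central projections. This proves (c).
\end{proof}

\section{The density inside a simplex}\label{sec:simplex}

Let $d_k$ be the value of $d$ when $z_1=\dots=z_k=0$ and $z_{k+1}=\dots=z_4=1$. To compute these numbers, let $f_k(s)=d(\frac12,\dots,\frac{k}{k+1},s,\dots,s)$ for $0\le k\le3$. For $1\le k\le3$, the ratio $\xi_{k+1}/\xi_k$ has density $(4-k)r^{3-k}$ and is independent of $\xi_1,\dots,\xi_k$. Hence $f_0(s)=1/(4s^2)$ and
\begin{equation}\label{eq:rec}
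f_k(s)=\int_0^1(4-k)r^{3-k}f_{k-1}\Big(\tfrac k{k+1}+\big(s-\tfrac k{k+1}\big)r^2\Big)\,dr .
\end{equation}
This gives $f_1(s)=\frac3{2y^3}\big(\arctan y-\frac y{1+y^2}\big)$ with $y^2=2s-1$, and one more integration gives $d_2=f_2(1)$.

All clusters of $D_4$ have excess $0$, as its squared distances are even. There is no five-point cluster, since the Gram determinant $5$ of its edge vectors at one vertex is not a multiple of $4$. Only isolated points are at distance at least $1$ from $D_4$. So for $\Xi=D_4$ we have $\theta=1$ and $k=3$ almost surely, and Lemma~\ref{lem:flag}(a) gives $d_3=\pi^2/16$.

Finally, $d_4=\sigma_4$ is the density in the regular simplex of edge $\sqrt2$. Its volume is $\sqrt5/24$. By the formulas of Gram and Girard, its normalized vertex angles add up to $\frac5{2\pi}\arccos\frac14-1$. Altogether, to seven decimals,
\begin{gather*}
d_0=\tfrac14,\qquad d_1=\tfrac{3(\pi-2)}8\approx0.4280972,\qquad d_2=\tfrac{3\pi(2\sqrt3-3)}8\approx0.5467568,\\
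d_3=\tfrac{\pi^2}{16}\approx0.6168503,\qquad d_4=\tfrac{3\pi^2}{\sqrt5}\Big(\tfrac5{2\pi}\arccos\tfrac14-1\Big)\approx0.6478180 .
\end{gather*}
We put $c_j=d_j-d_{j-1}$, so that $c_4\approx0.0309677$.

\begin{lemma}\label{lem:gain}
Every flag satisfies $d(s_1,\dots,s_4)\le d_4-c_4\sum_{j=1}^4G_j(e_j)$, where
\begin{align*}
G_1(e)&=\frac{e(16.54+5.75e)}{(2+e)^2},& G_2(e)&=\frac{e(14.35+3.83e)}{(3+e)^2},\\
G_3(e)&=\frac{e(10.43+2.26e)}{(4+e)^2},& G_4(e)&=\frac{e(5.47+e)}{(5+e)^2}.
\end{align*}
\end{lemma}

\begin{proof}
Regard $d$ as a function of $z\in[0,1]^4$ through \eqref{eq:z}. The coefficients in \eqref{eq:S} are nonnegative, so every partial derivative of order $i$ has the sign $(-1)^i$.

Start from $z=0$ and raise the coordinates to their values in the order $z_4,z_3,z_2,z_1$. The mixed second derivatives are nonnegative. Hence raising $z_j$ lowers $d$ by at least $\psi_j(0)-\psi_j(z_j)$, where $\psi_j(z)$ is the value of $d$ at $(0,\dots,0,z,1,\dots,1)$, with $z$ in place $j$.

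We have $\psi_j(0)=d_j$ and $\psi_j(1)=d_{j-1}$. Let us compute $m_j=-\psi_j'(1)$. Formula \eqref{eq:rec} is an average over a ball of dimension $4-k$ and squared radius $s-\frac k{k+1}$. Differentiating it gives
$$
f_k'(1)=-\tfrac12(4-k)(k+1)\,c_k\quad(1\le k\le3),\qquad\text{while}\quad f_0'(1)=-\tfrac12 .
$$
When $z_j=\dots=z_4=1$, the variable $1-(\xi_{j+1}/\xi_j)^2$ is independent of $(S,\xi_j)$ and has mean $2/(6-j)$. So $\psi_j'(1)=\frac{2}{(6-j)(j+1)}f_{j-1}'(1)$, that is,
$$
m_1=\tfrac1{10},\qquad m_2=\tfrac12c_1,\qquad m_3=\tfrac12c_2,\qquad m_4=\tfrac25c_3 .
$$
Since $\psi_j'''\le0$, the function $\psi_j$ lies below the quadratic that agrees with it at $0$ and agrees with it to first order at $1$. Therefore
$$
\psi_j(0)-\psi_j(z_j)\ge c_jz_j+(c_j-m_j)z_j(1-z_j)=\frac{e_j\big((j+1)(2c_j-m_j)+c_je_j\big)}{(j+1+e_j)^2}.
$$
For $j=1,\dots,4$, the ratios $(j+1)(2c_j-m_j)/c_4$ are approximately $16.546$, $14.364$, $10.444$, $5.473$. The ratios $c_j/c_4$ are approximately $5.751$, $3.832$, $2.263$, and exactly $1$. The lemma follows.
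\end{proof}

We now use Lemma~\ref{lem:walk} to replace the excesses of the faces by the excess of the whole simplex. Define
$$
H_1=G_1,\qquad H_j(e)=G_j(e)+\frac{j-1}{j+1+e}H_{j-1}(e)\quad(j=2,3,4).
$$

\begin{prop}\label{prop:H}
We have
$$
\E\,d\ \le\ d_4-c_4\,\E\big[H_3(e_3)+G_4(e_4)\big]\ \le\ d_4-c_4\,\E\,H_4(e_4).
$$
\end{prop}

\begin{proof}
Each $G_j(e)/e$ is positive and decreasing, and by induction so is each $H_j(e)/e$. Suppose that $0<e_j<\infty$, where $j\ge2$. As $e_{j-1}\le e_j$, we have $H_{j-1}(e_{j-1})\ge e_{j-1}H_{j-1}(e_j)/e_j$. Average this over $F_{j-1}$, using Lemma~\ref{lem:flag}(b) and \eqref{eq:walk}. The result is
$$
\E\,H_{j-1}(e_{j-1})\ge\E\Big[\frac{j-1}{j+1+e_j}H_{j-1}(e_j)\Big],
$$
because flags with $e_j\in\{0,\infty\}$ contribute nothing to the right side. Thus $\E[H_{j-1}(e_{j-1})+G_j(e_j)]\ge\E\,H_j(e_j)$. Apply this for $j=2,3,4$ in Lemma~\ref{lem:gain}.
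\end{proof}

\begin{lemma}\label{lem:tau}
For all $e\in[0,\infty]$,
$$
1-H_4(e)\le\tau(e):=\frac{\max\{1.92-e,\,0\}}{1.92+1.8e}.
$$
There is also a constant $c>0$ such that $H_4(e)-1\ge c/(5+e)$ for $e\ge2$.
\end{lemma}

\begin{proof}
Expanding the recursion gives $H_4(e)=eN(e)/M(e)$, where $M(e)=\big((2+e)(3+e)(4+e)(5+e)\big)^2$ and
\begin{align*}
N(e)={}&e^7+30.25e^6+387.43e^5+2722.06e^4\\
&+11325.19e^3+27896.95e^2+37696.68e+21625.32 .
\end{align*}
Rounded to integers, and listed from the highest degree down, the coefficients of $P_1=eN-M$ and $P_2=(1.92+1.8e)N-2.8M$ are
\begin{align*}
P_1:&\quad 2,\ 49,\ 426,\ 1732,\ 2669,\ -3059,\ -15335,\ -14400;\\
P_2:&\quad -1,\ -22,\ -191,\ -785,\ -1249,\ 1320,\ 7299,\ 7815,\ 1201 .
\end{align*}
By Descartes' rule each has exactly one positive root. We have $P_1(1.92)>1100$ and $P_2(1.92)=2.8P_1(1.92)$. Hence $P_1>0$ on $[1.92,\infty)$ and $P_2>0$ on $[0,1.92]$. These two inequalities give $1-H_4\le\tau$. The last assertion follows because $P_1$ has degree $7$ and $M$ has degree $8$.
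\end{proof}

Combining Proposition~\ref{prop:H} with Lemma~\ref{lem:tau}, we arrive at
\begin{equation}\label{eq:main}
\frac{\delta(\Xi)}{\theta}=\E\,d\ \le\ \frac{\pi^2}{16}+c_4\,\E\,\tau(e_4).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} for periodic packings]
We have $\tau\le1$, and $\tau(e_4)=0$ unless $x$ lies in a tight simplex. So $\theta\,\E\,\tau(e_4)\le\nu$, and the bound follows from \eqref{eq:main}. We saw above that $D_4$ has no five-point cluster.
\end{proof}

\section{Simplices around a triangle}\label{sec:planar}

This section shows that the weight $\tau$ cannot be close to $1$ all the way around a triangle.

\begin{prop}\label{prop:planar}
For every three-point cluster $T$ we have $\E\big[\tau(e_4)\,\big|\,F_2=T\big]\le\varphi:=0.553$.
\end{prop}

\begin{proof}
We use the constants
$$
\alpha=\arcsin\tfrac14=0.25268\ldots,\qquad U=2\sqrt{3/5}\,(1-\varphi)=0.69248\ldots .
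$$

\noindent\textit{Step 1: the polygon.}
Let $\eta=e(T)$ and $\Omega=4+\eta$. Take $o_T$ as the origin, and let $\Pi$ be $D(T)$ dilated by the factor $\sqrt{(3+\eta)(4+\eta)}$. It is the intersection of a polygonal region with the disc of squared radius $\Omega$.

The \emph{sides} of $\Pi$ correspond to the four-point clusters $Q\supset T$. The foot of the perpendicular from the origin lies inside the side. In this proof the letters $x,y$ denote the squared distances of sides from the origin. The \emph{vertices} of $\Pi$ in the open disc correspond to the five-point clusters $F\supset T$, and $r$ denotes the squared norm of a vertex. By the definition of the excess,
\begin{equation}\label{eq:xr}
\frac x{\Omega-x}=\frac{1+e(Q)-\eta}{3+\eta},\qquad \frac r{\Omega-r}=\frac{2+e(F)-\eta}{3+\eta}.
\end{equation}
As $e(Q)\ge\eta$, every side has $x\ge1$. By \eqref{eq:super}, two sides that meet in a vertex satisfy
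\begin{equation}\label{eq:corner}
\frac r{\Omega-r}\ge\frac x{\Omega-x}+\frac y{\Omega-y}.
\end{equation}

We claim that the angle $\gamma$ between the feet of any two sides satisfies
\begin{equation}\label{eq:angle}
\gamma\ge\arccos\big(\sqrt{xy}/\Omega\big)\ge\arccos\big(\sqrt{xy}/4\big).
\end{equation}
Suppose first that their lines meet in the open disc. Then the five centers involved form a cluster, so the lines meet in a vertex, and
\begin{equation}\label{eq:gamma}
\gamma=\arccos\sqrt{x/r}+\arccos\sqrt{y/r}.
\end{equation}
This expression increases with $r$. When equality holds in \eqref{eq:corner}, the addition formula shows that its cosine is $\sqrt{xy}/\Omega$. If the lines do not meet in the open disc, they cut off non-overlapping segments of it. Then $\gamma\ge\arccos\sqrt{x/\Omega}+\arccos\sqrt{y/\Omega}$, and \eqref{eq:angle} follows again.

The \emph{kite} of a vertex is the quadrilateral spanned by the origin, the vertex and the two adjacent feet. Give the kite of $F$ the weight $\tau(e(F))$, and give the rest of $\Pi$ the weight $0$. By Lemma~\ref{lem:flag}(c), we must show that the mean weight on $\Pi$ is at most $\varphi$.

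\medskip
\noindent\textit{Step 2: heavy kites.}
Call a kite \emph{heavy} if $e=e(F)<1.92$. For a heavy kite, \eqref{eq:xr} gives
\begin{equation}\label{eq:r}
r=\frac{4(2+e)-\eta(2+\eta-e)}{5+e}\le\frac{4(2+e)}{5+e}<2.4 .
\end{equation}
Since $x,y\ge1$, it follows from \eqref{eq:gamma} that its angle at the origin satisfies
\begin{equation}\label{eq:cos}
\cos\gamma\ge\frac2r-1\ge\frac{1-e}{4+2e}.
\end{equation}
The map $\xi\mapsto\Omega\xi/(4-\eta\xi)$ takes $x/(\Omega-x)$ to $x/(4-x)$. It is increasing and convex and fixes $0$, so it is superadditive. Thus \eqref{eq:corner} holds for a heavy kite with $4$ in place of $\Omega$. By \eqref{eq:r} we have $r/(4-r)\le(2+e)/3$, and therefore
\begin{equation}\label{eq:chi}
e\ge\chi(x)+\chi(y),\qquad\text{where}\quad\chi(x)=\frac{3x}{4-x}-1 .
\end{equation}

Let $K$ be the disc of squared radius $2.4$ about the origin. It contains all heavy kites, so it suffices to bound the mean weight on $\Pi\cap K$. Let $n$ be the number of sides with $x<2.4$. If $n\le1$, there is no heavy kite and we are done. Otherwise the rays through the feet of these $n$ sides cut $\Pi\cap K$ into $n$ \emph{sectors}. Each sector is a heavy kite or has weight $0$.

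For a sector, let $\gamma$ be its angle, $\tau$ its weight and $A$ twice its area. We define its \emph{score} as $W=A(\varphi-\tau)$. Our goal is to prove that $\sum W\ge0$.

At the angle $\vartheta$ from its first ray, a sector extends to the distance
$$
\min\big\{\sqrt x\sec\vartheta,\ \sqrt y\sec(\gamma-\vartheta),\ \sqrt{2.4}\big\},
$$
where the secant is read as $\infty$ from $\pi/2$ on. So $A$ is an increasing function of each of $x,y,\gamma$. Let
$$
\sigma(x)=2.4\arccos\sqrt{x/2.4}-\sqrt{x(2.4-x)}
$$
be the area of the segment that a side cuts off from $K$. Then $\sigma(1)<0.9027$, and
\begin{equation}\label{eq:area}
A\ge2.4\gamma-\sigma(x)-\sigma(y),
\end{equation}
with equality if the two sides do not meet inside $K$.

Suppose that $W<0$. Then the sector is a heavy kite, and
$$
0<\tau-\varphi\le(1-\varphi)\,\frac{1-2.3e}{1+0.9e}.
$$
So $e<\frac12$ and $r<2$. As $x,y\ge1>r/2$, we get from \eqref{eq:r}
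$$
A=\sqrt{x(r-x)}+\sqrt{y(r-y)}\le2\sqrt{r-1}\le2\sqrt{3/5}\,(1+e/2).
$$
Hence
\begin{equation}\label{eq:neg}
W<0\quad\Longrightarrow\quad e<\tfrac12\ \text{ and }\ W\ge-U(1-2e).
\end{equation}
In particular, every score is at least $-U$.

\medskip
\noindent\textit{Step 3: at most four sectors.}
We claim that every sector satisfies
\begin{equation}\label{eq:four}
W\ge U\min\Big\{3,\ \frac{\gamma-\pi/2}{\alpha}\Big\}.
\end{equation}
This settles the case $n\le4$. Indeed, if the minimum is $3$ for some sector, that sector makes up for the others. If not, then $\sum W\ge U(2\pi-n\pi/2)/\alpha\ge0$.

If $W<0$, then \eqref{eq:cos} gives $\cos\gamma\ge\frac14-\frac38e$. So $\pi/2-\gamma\ge\alpha-0.39e\ge\alpha(1-2e)$, and \eqref{eq:four} follows from \eqref{eq:neg}. If $W\ge0$ and $\gamma\le90^\circ$, there is nothing to prove.

If $90^\circ<\gamma\le100^\circ$, then $A\ge2$ by monotonicity. A heavy kite with such an angle has $e>1$ by \eqref{eq:cos}, so in any case $\tau<\frac14$. Thus $W>0.6$, whereas the right side of \eqref{eq:four} is less than $0.48$.

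If $\gamma\ge100^\circ$, the sector is not heavy, because $\cos100^\circ<-\frac18$. By \eqref{eq:area}, $W\ge\varphi(2.4\gamma-1.8054)$. This increasing linear function exceeds $1.3$ at $\gamma=100^\circ$. At $\gamma=\pi/2+3\alpha$ it exceeds $2.09>3U$. So \eqref{eq:four} holds in this range too.

\medskip
\noindent\textit{Step 4: at least five sectors.}
Let $n\ge5$. Put
$$
b(x)=\arcsin(x/4)-\alpha\in[0,0.4],\qquad\beta=\pi/2-5\alpha=0.30739\ldots,
$$
and assign to a sector with sides $x,y$ the number $t=\min\{1,(b(x)+b(y))/\beta\}$.

By \eqref{eq:angle} and the convexity of the arcsine, $\gamma\ge\pi/2-\alpha-\frac12(b(x)+b(y))$. Summing over the sectors shows that the sum of $b$ over the $n$ sides satisfies
$$
\sum b\ge n(\pi/2-\alpha)-2\pi .
$$
For $n=5$ the right side is $\beta$. If we scale the numbers $b$ down until their sum is $\beta$, no $t$ increases and $\sum t$ becomes $2$. So $\sum t\ge2$. For $n\ge6$ we use $t\ge(b(x)+b(y))/0.8$, which gives $\sum t\ge2.5(1.318n-6.284)$. In both cases $\sum t\ge2n/5$. It therefore suffices to prove that
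\begin{equation}\label{eq:five}
W\ge U\big(\tfrac52t-1\big).
\end{equation}

We have $\chi(x)=3/(1-\sin(\alpha+b))-4$, which is an increasing convex function of $b=b(x)$. So by \eqref{eq:chi} a heavy kite satisfies
$$
e\ge\ell(t):=\frac6{1-\sin(\alpha+t\beta/2)}-8 .
$$
The function $\ell$ is convex, and $\sin(\alpha+\beta/2)=\sqrt{10}/8$. We find $\ell(0)=0$, $\ell'(0)>1.58$, $\ell(1)>1.92$ and $\ell'(1)<2.32$. Its two end tangents give
\begin{equation}\label{eq:et}
e\ge1.58\,t\qquad\text{and}\qquad e\ge1.92-2.32(1-t).
\end{equation}
For $t\le0.4$, inequality \eqref{eq:five} follows from \eqref{eq:neg} and the first of these bounds.

Now let $t\ge0.4$ and $u=1-t$. By \eqref{eq:et}, the weight of the sector satisfies
$$
\tau\le\frac{2.32u}{1.92+1.8\cdot0.632}\le0.76u .
$$
In Step 5 we show that
\begin{equation}\label{eq:Alow}
A\ge1.9-0.4u .
\end{equation}
Since $u\le0.6$, it follows that
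$$
W\ge(1.9-0.4u)(0.553-0.76u)\ge1.05-1.67u\ge U(1.5-2.5u),
$$
which is \eqref{eq:five}.

\medskip
\noindent\textit{Step 5: the area of a sector.}
By \eqref{eq:angle} and monotonicity, $A\ge A_0(x,y)$, where $A_0$ is the value of $A$ for $\gamma=\arccos(\sqrt{xy}/4)$. For this angle, the computation in Step 1 with $\Omega=4$ shows that the two lines meet in $K$ exactly when $\chi(x)+\chi(y)\le2.5$.

Assume first that $\chi(x)+\chi(y)\le2.5$, and put $X=x+y-1$. The convexity of $\chi$ gives $X\le17/7$. Since $xy\ge X$,
$$
A_0(x,y)=\frac{\sqrt{xy}\,(8-x-y)}{\sqrt{16-xy}}\ge A_1(X):=\frac{\sqrt X\,(7-X)}{\sqrt{16-X}} .
$$
The function $A_1$ is increasing and log-concave on $[1,2.5]$. Moreover, $x-1=4\sin(\alpha+b)-1$ is an increasing concave function of $b$. It vanishes at $0$ and equals $9/8$ at $\beta$. Hence $X\ge1+9t/8$, and
$$
A_0\ge A_1(1)^uA_1(17/8)^{1-u}\ge1.549^u\cdot1.907^{1-u}\ge1.9-0.4u .
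$$
On the curve $\chi(x)+\chi(y)=2.5$ we have $\chi(X)\ge2.5>\chi(17/8)$, again by convexity. So $A_0>1.9$ on this curve.

In the rest of the square $[1,2.4]^2$ we have
$$
A_0=2.4\arccos(\sqrt{xy}/4)-\sigma(x)-\sigma(y).
$$
This is concave in $\sqrt x$ for fixed $y$, and concave in $\sqrt y$ for fixed $x$. So its minimum there is attained on the curve or at one of the corners $(1,2.4)$, $(2.4,1)$, $(2.4,2.4)$. The values at these corners exceed $1.91$, $1.91$ and $2.22$. This proves \eqref{eq:Alow}, and with it the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound} for periodic packings]
Flags with $k<2$ have $\tau(e_4)=0$. So Proposition~\ref{prop:planar} gives $\E\,\tau(e_4)\le0.553$, and \eqref{eq:main} yields
\begin{equation}\label{eq:final}
\frac{\delta(\Xi)}{\theta}\le\frac{\pi^2}{16}+0.553\,c_4<0.63398 .
\end{equation}
As $\theta\le1$, the claim follows.
\end{proof}

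\begin{remark}
The planar argument is close to sharp. Take $\eta=0$ and five sides with $x=1,1,1,1,\frac52$, with equality in \eqref{eq:angle} for consecutive sides. This pentagon has three kites with $e=0$ and two with $e=4$, and its mean weight is $6/11=0.545\ldots$. A substantially better bound on $\E\,\tau(e_4)$ would have to use constraints beyond those of Step 1.
\end{remark}

\section{Stability for periodic packings}\label{sec:stab}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
All implied constants below are absolute.

\medskip
\noindent\textit{Step 1: discarding a small set.}
Every flag has $e_4\ge2$, so $H_4(e_4)-1\ge c/(5+e_4)$ by Lemma~\ref{lem:tau}. We also have $G_4(e)-1\ge-5/(5+e)$ and $H_3(e)\ge e/(4+e)$. Take a convex combination of the two bounds in Proposition~\ref{prop:H}, with a small fixed coefficient on the first. This gives, for some $c'>0$,
$$
\E\,d\le\frac{\pi^2}{16}-c'\,\E\,\mu,\qquad\text{where}\quad\mu=\frac{e_3}{4+e_3}+\frac1{5+e_4}.
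$$
Since $\theta\,\E\,d\ge(1-\varepsilon)\pi^2/16$, we get $\theta\ge1-\varepsilon$ and $\E\,\mu=O(\varepsilon)$.

Set $\mu=1$ outside $\Xi+B^4$. Then the mean of $\mu$ over $\R^4$ is $O(\varepsilon)$. Fix a large absolute constant $C_0$. By Markov's inequality there is a number $\zeta=O(R^4\varepsilon/p)$ such that, with probability at least $1-p$,
$$
\int_{x+C_0RB^4}\mu\le\zeta .
$$
Fix such a point $x$. If $C$ is large enough, then $\zeta$ is as small as we need. All the clusters considered below, and their pieces, lie within distance $O(R)$ of $x$, and $C_0$ is chosen to cover them.

\medskip
\noindent\textit{Step 2: the neighborhood of a triangle.}
Call a four-point cluster $Q$ \emph{good} if $e(Q)\le1$. We have $\mu\ge\frac15$ unless $F_3$ is a good cluster. So there is a good cluster within distance $O(1)$ of $x$.

Let $T$ be a triangle of a good cluster $Q$. Each half of the side $D(Q)$ of $D(T)$ gives pieces that are orthoschemes. Their legs satisfy $h_j^2\ge\frac1{30}$, because $1/(1-s_j)$ grows by at least $1$ at each step and is at most $5$ for $j\le3$. So their volumes are bounded below, and $\mu=O(\zeta)$ on them. Thus $e(T)\le e(Q)=O(\zeta)$, and both ends of $D(Q)$ are within $O(\zeta)$ of the circle that truncates $D(T)$. It follows that all edges of $Q$ have length $\sqrt2+O(\zeta)$, and that each half of $D(Q)$ subtends the angle $60^\circ+O(\zeta)$ at $o_T$.

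The part of $D(T)$ outside the cones over its good sides has $\mu\ge\frac15$, so its area is $O(\zeta)$. As $D(T)$ contains the disc of radius $1/\sqrt{20}$ about $o_T$, this part subtends a total angle $O(\zeta)$. Hence $T$ lies in exactly three good clusters, and the dihedral angles between them are $120^\circ+O(\zeta)$.

\medskip
\noindent\textit{Step 3: conclusion.}
The Delaunay tiling of $D_4$ consists of regular cross-polytopes. Each of its triangles lies in three regular tetrahedra, at mutual angles of $120^\circ$. Choose a congruent copy $\Lambda$ of $D_4$ with a tetrahedron $Q_0$ that is within $O(\zeta)$ of a good cluster near $x$.

Let $w\in\Lambda\cap(x+(R+1)B^4)$. There is a chain $Q_0,\dots,Q_m$ of tetrahedra of $\Lambda$, with consecutive members sharing a triangle, such that $w\in Q_m$ and $m=O(R)$. We construct orientation-preserving isometries $\Phi_i$, starting with the identity, such that $\Phi_iQ_i$ is within $C_1\zeta$ of a good cluster. Here $C_1$ is an absolute constant.

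Given $\Phi_i$, Step 2 provides a good cluster within $O(\zeta)$ of $\Phi_iQ_{i+1}$. By the edge bound in Step 2, which does not depend on $i$, this cluster is within $C_1\zeta$ of a regular tetrahedron $\Phi_{i+1}Q_{i+1}$. A tetrahedron determines an orientation-preserving isometry of $\R^4$, and so $\|\Phi_{i+1}w-\Phi_iw\|=O(R\zeta)$. Summing over $i$, we see that $w$ is within $O(R^2\zeta)\le\varrho$ of $\Xi$.

Conversely, let $v\in\Xi\cap(x+RB^4)$. The covering radius of $D_4$ is $1$, so $v$ is within distance $1$ of some such $w$. The center found near $w$ is at distance at most $1+\varrho<\sqrt2$ from $v$. It therefore equals $v$.
\end{proof}

\section{Corollaries about finite packings and general packings}\label{sec:general}

Our estimates compare the packing with $\Xi+B^4$, so they apply to finite sets with no error term.

\begin{cor}\label{cor:finite}
Let $\Xi\subset\R^4$ be finite, with pairwise distances at least $\sqrt2$. Then
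$$
V\big(\Xi+\tfrac{\sqrt2}2B^4\big)\le0.63398\,V(\Xi+B^4).
$$
If $\Xi$ has no tight simplices, then $\#\Xi\le\frac12V(\Xi+B^4)$.
\end{cor}

\begin{proof}
Repeat $\Xi$ along a lattice so sparse that the copies of $\Xi+B^4$ are disjoint. This creates no new clusters. Apply \eqref{eq:final} and \eqref{eq:main}, and note that a ball of radius $\frac{\sqrt2}2$ has volume $\pi^2/8$.
\end{proof}

For an arbitrary packing, apply Corollary~\ref{cor:finite} to $\Xi\cap RB^4$. Its unit neighborhood lies in $(R+1)B^4$. Letting $R\to\infty$ completes the proofs of Theorems~\ref{thm:bound} and~\ref{thm:sharp}.

Finally, Theorem~\ref{thm:sharp} shows that $D_4$ is optimal in an explicit neighborhood of itself among all packings. The comparison lattice may change from place to place.

\begin{cor}
Let $\Xi+\frac{\sqrt2}2B^4$ be a packing. Suppose that, for every open unit ball, the centers in that ball are all within distance $0.07$ of some congruent copy of $D_4$. Then the upper density of the packing is at most $\pi^2/16$.
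\end{cor}

\begin{proof}
Since $\sqrt{6/7}+0.07<1$, a tight simplex would give a five-point cluster in $D_4$. There is no such cluster, so Theorem~\ref{thm:sharp} applies.
\end{proof}

\end{document}
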